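\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf n}

\begin{document}

\title{\bf Sharp boundary conditions for pathwise uniqueness of reflecting Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how smooth a domain must be for normally reflecting Brownian motion to be a function of its driving noise. In every dimension $d\ge3$, pathwise uniqueness holds in all $C^{1,\gamma}$ domains if and only if $\gamma\ge1/2$. In the plane, where it is known to hold for Lipschitz constants at most one, we show that it can fail for every Lipschitz constant larger than one. In the counterexamples the law of the solution is unique, but there is no strong solution. The proofs treat two solutions as a fast--slow system whose fast component is null recurrent, and average that component by means of correctors.
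\end{abstract}

\noindent{\bf Key words}: \textit{Skorokhod equation, pathwise uniqueness, strong solution, Lipschitz domain, averaging, null recurrent fast component.}

\section{Introduction}

Reflecting Brownian motion in a domain $\Omega\subset\R^d$ moves like a Brownian motion $W$ inside $\Omega$ and is pushed along the inner unit normal $\nn$ at the boundary. It is described by the Skorokhod equation
\begin{equation}\label{SK}
X(t)=x+W(t)+\int_0^t\nn(X(s))\,dK(s),\qquad X(t)\in\overline\Omega,
\end{equation}
where $K$ increases only when $X\in\partial\Omega$. On the half line, for example, $K(t)=\sup_{s\le t}(x+W(s))^-$, so that $X$ is an explicit function of $W$. A basic question is for which domains the noise still determines the path.

This is so for convex domains \cite{T} and for $C^2$ domains \cite{LS}. In a Lipschitz domain, reflecting Brownian motion still satisfies \eqref{SK}, see \cite{BH1}, but less is known about pathwise uniqueness. Bass, Burdzy and Chen \cite{BBC} proved it for planar domains with Lipschitz constant less than one, and Bass and Burdzy \cite{BB1} covered the constant one. Larger constants were left open. Pathwise uniqueness in $C^{1,\gamma}$ domains was asserted for all $\gamma>0$ in \cite{BH2}, but the proof of strong existence there has a gap. Bass and Burdzy \cite{BB2} then proved it for $\gamma>1/2$ and $d\ge3$, and conjectured that it can fail for smaller exponents. The counterexamples known to us concern other situations: oblique reflection in a quadrant \cite{BB3}, and solutions in three-dimensional Lipschitz domains when the usual restrictions on $K$ are dropped \cite{BBC}.

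Our approach comes from averaging theory. Khasminskii and Krylov \cite{KK} studied diffusions with a one-dimensional null recurrent fast component, and Bahlali, Elouaflin and Pardoux \cite{BEP} extended their results to semilinear PDEs. No invariant probability measure is available in that setting. Instead one freezes the slow variables, solves
\begin{equation}\label{KK}
a_{00}\,\partial_z^2V=g,\qquad V|_{z=0}=\partial_zV|_{z=0}=0
\end{equation}
in the fast variable $z$, and applies It\^o's formula to the corrector $V$. In \cite{BEP} the frozen variables include the unknown solution of a backward equation.

Two solutions of \eqref{SK} driven by the same noise form a system of this kind. The distance to the boundary is fast and null recurrent, and the unknown separation of the two solutions is slow. In suitable coordinates, a tangential separation of size $h$ is a martingale whose diffusion coefficient is of order $h^\gamma$ in a boundary layer of width $h$. Averaging suggests a variance $h^{1+2\gamma}$ per unit of local time, which is the variance of a Lipschitz equation when $\gamma=1/2$.

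\medskip We have two goals:
\begin{enumerate}
\item to prove that for every $d\ge3$ pathwise uniqueness holds at $\gamma=1/2$, and fails in an explicit domain for each $\gamma<1/2$;
\item to prove that the Lipschitz constant one cannot be improved in the plane.
\end{enumerate}

Several other known ideas enter the proofs. Harmonic coordinates play the role of Zvonkin's transformation \cite{Z}. Oscillation at all scales was used by Barlow \cite{Ba} to rule out strong solutions of one-dimensional equations, and the role of the two-point motion is familiar from \cite{YW,LR}. That reflection projects the separation on the tangent line is the basis of \cite{BCJ}. The planar proof ends with the hole-filling device of elliptic regularity theory.

Section 2 fixes the notation and Section 3 states the two theorems, which are proved in Sections 4 and 5. Three auxiliary lemmas are gathered in the Appendix.

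\section{Notations and assumptions}

\subsection{Notations}
We write $x=(x',x_d)$, $\HH=\{x_d>0\}$ and $\Omega_f=\{x_d>f(x')\}$. We fix a smooth nonincreasing function $\chi$ on $[0,\infty)$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The positive constants $c$ and $C$ may change from line to line.

A change of variables will turn \eqref{SK} into
\begin{equation}\label{HS}
Y(t)=y+\int_0^t\sigma(Y)\,dW+e_dL(t),\qquad Z:=Y_d\ge0,
\end{equation}
where $L$ is continuous and nondecreasing, and increases only when $Z=0$. For two solutions $Y,\tilde Y$ with the same $W$ we put
$$D=Y-\tilde Y,\qquad \Sigma=\sigma(Y)-\sigma(\tilde Y).$$
Then
\begin{equation}\label{D}
dD=\Sigma\,dW+e_d(dL-d\tilde L),\qquad
\begin{cases}Z=0,\ D_d\le0&dL\text{-a.e.},\\ Z=D_d\ge0&d\tilde L\text{-a.e.}\end{cases}
\end{equation}
Thus reflection can only decrease $|D_d|$.

\subsection{Assumptions}
Each coefficient $\sigma$ below will be shown to have the following properties.
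\begin{trivlist}
\item{\bf(A1)} $\sigma$ and $\sigma^{-1}$ are bounded, and $\sigma$ is continuous in the open half space $\HH$.
\item{\bf(A2)} For each $y\in\overline\HH$, equation \eqref{HS} has a weak solution, which is unique in law.
\end{trivlist}

Under these conditions we define a \emph{kicked pair} with parameters $\delta>0$ and $B\ge2$ as follows. The process $Y$ solves \eqref{HS}, and $\tilde Y=Y$ until $Y$ first hits $\partial\HH$. \emph{We take this hitting time as the origin of time.} From then on $\tilde Y$ also follows \eqref{HS}, with the same $W$, except that it receives a \emph{kick} whenever $|D|\le\delta$. A kick is a jump parallel to $e_1$ which increases $|D_1|$ by $B\delta$. The first kick occurs at time $0$. There are no kicks after a stopping time $\tau$, which will be specified in each case.

To construct the pair, use after each kick the Yamada--Watanabe coupling \cite{YW} of two weak solutions. Kicks do not accumulate, because $\sigma$ is bounded and $D$ must move by at least $\delta$ between two of them.

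\section{The main results}

\begin{definition}
A solution of \eqref{SK} is a continuous pair $(X,K)$ satisfying \eqref{SK}, adapted to a filtration for which $W$ is a Brownian motion, such that $K$ is nondecreasing and increases only when $X\in\partial\Omega$. If $\partial\Omega$ is merely Lipschitz, we also require that $\int1_A(X)dK=0$ a.s. for each set $A$ of surface measure zero. The solution is \emph{strong} if it is adapted to the augmented filtration of $W$. \emph{Pathwise uniqueness} means that two solutions with the same $x$, the same filtration and the same $W$ coincide.
\end{definition}

\begin{theorem}\label{th1}
Let $d\ge3$.

\noindent(i) Pathwise uniqueness holds for \eqref{SK} in every $C^{1,1/2}$ domain of $\R^d$.

\noindent(ii) For each $\gamma\in(0,1/2)$ there is a $C^{1,\gamma}$ domain in $\R^d$ in which, for every starting point, pathwise uniqueness fails and there is no strong solution. For $d=3$ one can take $\Omega_{\eps f}$, with
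\begin{equation}\label{f}
f(x_1,x_2)=\sum_{j\ge0}2^{-j(1+\gamma)}\big[\cos\big(2^j(Nx_2+x_1)\big)+\cos\big(2^j(Nx_2-x_1)\big)\big],
\end{equation}
where $N=N(\gamma)$ is a large integer and $\eps>0$ is small.
\end{theorem}

\begin{theorem}\label{th2}
For each $\Lambda>1$ there is a function $f:\R\to\R$ with Lipschitz constant $\Lambda$ which has the following property. From every point of $\overline{\Omega_f}$ there start two different solutions of \eqref{SK} with the same $W$, and both are reflecting Brownian motions. Moreover, reflecting Brownian motion in $\Omega_f$ is not a strong solution.
\end{theorem}

\begin{remark}
With positive probability the two solutions separate before leaving some ball. So uniqueness also fails, from the given point, in bounded domains of the same class which agree with ours in that ball. Theorem \ref{th1}(ii) shows that the assertion of \cite{BH2} on pathwise uniqueness is false for $\gamma<1/2$ and $d\ge3$.
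\end{remark}

\section{Proof of Theorem \ref{th1}.}

\subsection{Uniqueness at the exponent $1/2$.}
Two solutions can only separate at a boundary point. After a rotation and a dilation, a neighbourhood of such a point in $\Omega$ is a piece of a domain $\Omega_{\eps f}$, with $f$ periodic, $\|f\|_{C^{1,1/2}}\le1$ and $\eps$ as small as we wish. Countably many such neighbourhoods cover $\partial\Omega$. We restart at the time of separation and use the coordinates of Lemma \ref{coord}. It is then enough to consider \eqref{D} with $D(0)=0$, together with a stopping time $\tau\le1$ up to which $Z,\tilde Z\le1$ and $|D|\le1/4$, and to show that $D(\tau)=0$.

For $0<\delta<1/4$ put $h=(|D|^2+\delta^2)^{1/2}$ and $\ell=\log(1/h)\ge1$. By \eqref{Sig},
$$|\Sigma|^2\le Ch^2/(Z+h).$$
The function $-\log\ell$ increases with $|D_d|$, and its Hessian in $D$ is bounded by $C/(h^2\ell)$. Hence \eqref{D} gives
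\begin{equation}\label{loglog}
\E\big[\log\log(1/\delta)-\log\ell(\tau)\big]\le C\,\E\int_0^\tau g(Z,h)\,dt,\qquad g(z,h):=\frac1{(z+h)\ell}.
\end{equation}

To bound the right side we freeze $h$ and solve $V_{zz}=g$ as in \eqref{KK}:
$$V(z,h)=\frac1\ell\int_0^z\log(1+s/h)\,ds .$$
For $z\le1$ we have $0\le V_z\le2$, $|V_{zh}|\le C/(h\ell)$ and $|V_{zhh}|\le C/(h^2\ell)$. Consequently $0\le V\le2$, $|V_h|\le Cz/h$ and $|V_{hh}|\le Cz/h^2$.

Apply It\^o's formula to $V(Z,h)$. The term containing $V_{zz}$ is at least $cg\,dt$. The mixed second order term is bounded by $C|\Sigma|/(h\ell)\le C\sqrt g$. The second order term in $D$ is bounded by $CZ|\Sigma|^2/h^2\le C$. There is no $dL$ term, since $V_z=V_h=0$ at $z=0$. The coefficient of $d\tilde L$ is bounded, since $Z\le h$ there. As $\E\tilde L(\tau)\le1$, we obtain
$$\E\int_0^\tau(cg-C\sqrt g)\,dt\le C.$$
So the right side of \eqref{loglog} is bounded uniformly in $\delta$. The random variable on its left side is nonnegative, and tends to infinity as $\delta\to0$ on $\{D(\tau)\ne0\}$. Fatou's lemma proves (i).

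\subsection{Non-uniqueness below the exponent $1/2$.}
It suffices to treat $d=3$, since we may then take a product with $\R^{d-3}$. Let $f$ be given by \eqref{f}. This Weierstrass series belongs to $C^{1,\gamma}$. We use the coordinates of Lemma \ref{coord} in $\Omega_{\eps f}$, and set
$$p=1-2\gamma\in(0,1).$$

\begin{proposition}\label{P1}
There are $N$, $B$ and $h_0\in(0,1)$ such that the following holds for every small $\eps>0$. Consider a kicked pair with $(B+1)\delta<h_0$ and
$$\tau=1\wedge\inf\{t\ge0:\ Z(t)=1\text{ or }|D(t)|=h_0\},$$
and let $\mathcal N$ be the number of kicks. Then, with $C$ independent of $\delta$,
\begin{equation}\label{main}
\E L(\tau)+\delta^p\,\E\mathcal N\le C\,\E|D(\tau)|^p .
\end{equation}
\end{proposition}

Let us first deduce (ii). By \eqref{main}, the total length of the kicks has expectation at most $C\delta^{1-p}$. If pathwise uniqueness held, Lemma \ref{stab} would give $D(\tau)\to0$ in probability as $\delta\to0$, and then $\E L(\tau)\to0$ by \eqref{main}. But
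$$\E L(\tau)=\E Z(\tau)\ge\E Z(\tau)^2\ge\max\{c\,\E\tau,\ \PP(Z(\tau)=1)\}\ge c\,\PP(|D(\tau)|<h_0).$$
This is a contradiction. The last assertion of Lemma \ref{stab} completes the proof of (ii).

\medskip
The proposition rests on three lemmas. The first one gives the sign of the averaged operator. Put $k_\pm=(\pm1,N)$, $\nu=|k_\pm|$ and
$$m(t)=\sum_{j\in\mathbb Z}2^{-j(1+2\gamma)}(1-\cos2^jt),\qquad G_0(D')=\big(D_1^2+D_2^2/N^2\big)^{p/2}.$$

\begin{lemma}\label{sign}
For $N$ large there is $c>0$ such that, for all $D'\ne0$,
$$\sum_\pm m(k_\pm\cdot D')\,(k_\pm\cdot\nabla)^2G_0(D')\ge c .$$
\end{lemma}

\begin{proof}
The function $m$ is continuous, even and positive off $0$, and $m(2t)=2^{2-p}m(t)$. Hence $m(t)/m(t')\to1$ uniformly as $t/t'\to1$. Write $D'=(u,Nv)$, $r^2=u^2+v^2$ and $m_\pm=m(N^2v\pm u)$. Then $G_0=r^p$ and $k_\pm\cdot\nabla=\partial_v\pm\partial_u$, so the sum equals
$$pr^{p-2}\Big[p(m_++m_-)-2(2-p)\frac{uv}{r^2}(m_+-m_-)\Big].$$
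If $|v|\le pr/8$, the second term in the bracket is at most $\frac p2(m_++m_-)$ in absolute value. If $|v|\ge pr/8$, the same holds for large $N$, because $m_+/m_-\to1$ uniformly. So the sum is at least $\frac12p^2r^{p-2}(m_++m_-)$. This is a positive continuous function of $D'\neq0$, invariant under $D'\mapsto2D'$.
\end{proof}

We fix such an $N$. For $\kappa\in(0,1)$ and $h=|D|>0$ define
$$G(D)=G_0(D')\,\chi(|D_3|/|D'|)-\kappa D_3^2h^{p-2},\qquad w(z,D)=h^p(z+h)^{2\gamma-2}.$$
The function $G$ is smooth off $0$, homogeneous of degree $p$ and even in $D_3$. It satisfies
\begin{equation}\label{G3}
-\operatorname{sgn}(D_3)\,\partial_3G\ge\kappa p\,|D_3|\,h^{p-2}.
\end{equation}
Also $\int_{Rh}^\infty w\,dz=(1+R)^{-p}/p$ for $R\ge0$.

The fast variable is $\zeta=(x',z)\in\overline\HH$. Along the pair we take $\zeta=(X',Z)$, where $X=\Phi^{-1}(Y)$ solves \eqref{SK}. By Lemma \ref{coord},
\begin{equation}\label{zeta}
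d\zeta=(I+O(\eps))\,dW+(e_3+O(\eps))\,dL .
\end{equation}
We write $\langle\cdot\rangle$ for the Ces\`aro mean in $x'$.

\begin{lemma}\label{minor}
There are $\kappa,\eta,c_0,h_0\in(0,1)$ and a smooth function $q(\zeta,D)$, defined for $D\ne0$ and independent of $\eps$, with the following properties.

\noindent(a) $q$ is even in $D_3$, and $q(2\zeta,2D)=\frac12q(\zeta,D)$. For $1\le h\le2$ it is a finite sum $\sum_\mu q_\mu(z,D)e^{i\mu\cdot x'}$, and it is a constant multiple of $w$ for large $z$.

\noindent(b) $\bar q(D):=\int_0^\infty\langle q\rangle\,dz\ge c_0$ when $D_3=0$.

\noindent(c) If $\eps$ is small and $0<h\le h_0$, then $\frac12\nabla^2G(D):\Sigma\Sigma^*\ge\eps^2(q+\eta w)$ along the pair.
\end{lemma}

\begin{proof}
The function $\phi$ of Lemma \ref{coord} is $\sum_{j\ge0}2^{-j(1+\gamma)}\phi^0(2^j\,\cdot)$, where
$$\phi^0(\zeta)=\sum_\pm e^{-\nu z}\Big(\frac{k_\pm}{\nu}\sin(k_\pm\cdot x'),\ -\cos(k_\pm\cdot x')\Big).$$
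For $j\in\mathbb Z$ put
$$S_j(\zeta,D')=2^{-j\gamma}\big[\nabla\phi^0(2^jx',2^jz)-\nabla\phi^0(2^j(x'-D'),2^jz)\big].$$
Then
\begin{equation}\label{Sj}
|S_j|\le C2^{-j\gamma}\min(1,2^j|D'|)e^{-2^jz},\qquad\sum_j|S_j|\le C|D'|(z+|D'|)^{\gamma-1}.
\end{equation}
Take $\psi\in C_c^\infty(0,\infty)$ with $0\le\psi\le1$ and $\psi=1$ on $[1/P,P]$. For $D'\ne0$ set
$$S=\sum_j\psi(2^j|D'|)S_j,\qquad Q=\tfrac12\nabla^2G(D',0):SS^* .$$
By \eqref{Sj} and \eqref{Sig} there is $C_0$, independent of $\kappa$, $\psi$ and $\eps$, such that $|Q|\le C_0w$ when $D_3=0$, and such that always
\begin{equation}\label{crude}
|\tfrac12\nabla^2G(D):\Sigma\Sigma^*|\le C_0\eps^2w .
\end{equation}

The matrix $\nabla^2G(D',0)$ is block diagonal, with blocks $\nabla^2G_0$ and $-2\kappa|D'|^{p-2}$. The frequencies $\pm2^jk_+$ and $\pm2^jk_-$ are all distinct, so products of different waves have mean zero. The wave $2^jk_\pm$ contributes
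$$2^{1-2j\gamma}\,\psi(2^j|D'|)^2\,e^{-2^{j+1}\nu z}\big(1-\cos(2^jk_\pm\cdot D')\big)\,k_\pm\otimes k_\pm$$
to the upper block of $SS^*$. Integrating in $z$, we find that, uniformly in $D'$,
$$\int_0^\infty\langle Q\rangle dz=\frac1{2\nu}\sum_\pm m(k_\pm\cdot D')(k_\pm\cdot\nabla)^2G_0+O(\kappa)+O(P^{-p}).$$
By Lemma \ref{sign} we can fix $\kappa$ and $c_0$ so that this is at least $4c_0$ for all large $P$.

Fix $R\ge1$ with $2C_0(1+R)^{-p}\le pc_0$, and put $\eta=pc_0$. For $\beta\in(0,1/4)$ define
$$\omega=\chi\Big(\frac z{Rh}\Big)\chi\Big(\frac{|D_3|}{\beta h}\Big),\qquad q=\omega Q-\big(C_0(1-\omega)+2\eta\big)w .$$
Then (a) is clear. For $D_3=0$ we have $\bar q\ge4c_0-c_0-2c_0$, which is (b).

By \eqref{crude}, property (c) will follow if
\begin{equation}\label{close}
|\tfrac12\eps^{-2}\nabla^2G(D):\Sigma\Sigma^*-Q|\le\eta w\qquad\text{where }\omega\neq0 .
\end{equation}
With the notation of Lemma \ref{coord}, the map $\Phi\circ\Theta-\mathrm{id}$ is $C\eps$-Lipschitz, and its last component vanishes on $\partial\HH$. So $\Theta^{-1}X$ and $\Theta^{-1}\tilde X$ lie within $C\eps(Z+h)+|D_3|$ of $(X',Z)$ and $(X'-D',Z)$ respectively. Where $\omega\ne0$, the estimates \eqref{exp} and \eqref{Sj} and the H\"older continuity of $\nabla\phi$ therefore give
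$$|\eps^{-1}\Sigma-S|\le C\big((R\eps)^\gamma+\beta^\gamma+P^{-\gamma}+h_0^{1-\gamma}\big)h^\gamma .$$
On the same set we have $|S|\le Ch^\gamma$, $|\nabla^2G(D)-\nabla^2G(D',0)|\le C\beta h^{p-2}$ and $w\ge c_R/h$. Since $p-2+2\gamma=-1$, we obtain \eqref{close} by fixing $P$ large and $\beta,h_0$ small, and then taking $\eps$ small.
\end{proof}

\begin{lemma}\label{corr}
There is a smooth function $V(\zeta,D)$, even in $D_3$, such that
$$\tfrac12\Delta_\zeta V=-q,\qquad \partial_zV|_{z=0}=2\bar q(D),$$
and
\begin{equation}\label{Vb}
|\nabla_\zeta^a\nabla_D^bV|\le Ch^{p-b}(z+h)^{2\gamma-a}\qquad\text{for }a+b\le2 .
\end{equation}
\end{lemma}

\begin{proof}
Freeze $D$ and put $V=\sum_\mu V_\mu(z,D)e^{i\mu\cdot x'}$, where
$$V_0(z,D)=2\int_0^z\int_s^\infty q_0(s',D)\,ds'\,ds,$$
and where, for $\mu\ne0$, $V_\mu$ is the bounded solution of $V_\mu''-|\mu|^2V_\mu=-2q_\mu$ with $V_\mu'(0)=0$. Since $V(2\zeta,2D)=2V(\zeta,D)$, it suffices to check \eqref{Vb} for $1\le h\le2$. There $q_0$ and its $D$-derivatives are $O((1+z)^{2\gamma-2})$, which gives the bound for $V_0$. The finitely many other $q_\mu$ have compact support in $z$, so the corresponding $V_\mu$ and their derivatives decay exponentially.
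\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Let $F=G(D)+\eps^2V(\zeta,D)$, with $F=0$ when $D=0$. Up to time $\tau$ we have $Z,h\le1$, so that $|V|\le Ch^p$ and $|F|\le Ch^p$. We examine each term of It\^o's formula, using \eqref{D} and \eqref{zeta}.

\emph{The $dt$ term.} It is at least
$$\tfrac12\nabla^2G:\Sigma\Sigma^*-\eps^2q-C\eps^2\big(\eps|\nabla_\zeta^2V|+|\Sigma||\nabla_\zeta\nabla_DV|+|\Sigma|^2|\nabla_D^2V|\big).$$
By \eqref{Vb} and \eqref{Sig}, the last parenthesis is at most $C\eps w$. By Lemma \ref{minor}(c), the whole expression is at least $\eps^2(\eta-C\eps)w\ge0$.

\emph{The reflection terms.} Evenness and \eqref{Vb} give $|\partial_{D_3}V|\le C|D_3|/h$ for $z\le h$. Moreover $\bar q\ge c_0-C|D_3|/h$. By \eqref{G3}, the coefficient of $dL$ is at least
$$\kappa p|D_3|h^{p-2}+\eps^2\big(2c_0-C\eps-C|D_3|/h\big).$$
Since $h^{p-1}\ge1$, this is at least $c_0\eps^2$ for small $\eps$. Likewise the coefficient of $d\tilde L$ is at least $\kappa p|D_3|h^{p-2}-C\eps^2|D_3|/h\ge0$.

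\emph{The kicks.} Before a kick, $|G|\le C\delta^p$. After it, $G\ge\frac12(B\delta)^p$ if $B$ is large, because $G(\pm e_1)=1$. Fix $B$ so that $G$ jumps by at least $2\delta^p$. Then $F$ jumps by at least $\delta^p$ if $\eps$ is small.

The stochastic integrals are martingales, since $\delta\le h\le h_0$ on $[0,\tau]$. Taking expectations gives \eqref{main}.
\end{proof}

\section{Proof of Theorem \ref{th2}.}

We identify $\R^2$ with $\mathbb C$. The domain will carry bumps of many sizes, each with two straight sides of slopes $\pm\Lambda$. Since $\Lambda>1$, a bump can reverse the order of two nearby solutions.

\subsection{Construction of the domain.}
Let $\theta=\arctan\Lambda\in(\pi/4,\pi/2)$. Take an odd function $\vartheta\in C_c^\infty(-1,1)$ with $|\vartheta|\le\theta$ and $\vartheta=\theta$ on $[1/4,3/4]$. Put
$$\varphi(y)=\frac1\pi\int\frac{\vartheta(u)}{u-y}\,du .$$
This function is holomorphic in $\HH$ and smooth on $\overline\HH$, and $\operatorname{Im}\varphi$ is the Poisson integral of $\vartheta$. Moreover $|\varphi|\le C(1+|y|)^{-2}$ and $|\varphi'|\le C(1+|y|)^{-3}$.

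We shall choose a large number $R$ and then a much larger even integer $M$. Until the proof of Proposition \ref{P2}, constants do not depend on $M$, and dependence on $R$ is indicated. For $k\ge1$ put
$$m_k=Mk^2,\quad s_1=1,\quad s_{k+1}=\frac{s_k}{m_k^6},\quad \rho_k=\frac{s_k}{m_k},\quad r_k=\frac{s_k}{m_k^2},\quad h_k=\frac{s_k}{m_k^3}.$$
The cells of generation $1$ are the closed unit intervals centred at the integers. From each cell of generation $k$, with centre $a$, remove $(a-\rho_k,a+\rho_k)$ and cut the rest into cells of length $s_{k+1}$. These are the cells of generation $k+1$. Let $A_k$ be the set of centres of generation $k$, and let $\mathcal C$ be the closed set of points which lie in a cell of every generation. Since $\sum1/m_k<\infty$, the set $\mathcal C$ has positive Lebesgue measure.

The open discs $B(a,\rho_k/2)$, for $a\in A_k$ and $k\ge1$, are disjoint, and
\begin{equation}\label{far}
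\sum_{a\in A_k,\ |y-a|\ge\rho_k/2}\frac{r_k^2}{|y-a|^2}\le\frac C{m_k^2}.
\end{equation}
Define
$$\varphi_k(y)=\sum_{a\in A_k}\varphi\Big(\frac{y-a}{r_k}\Big),\qquad\sigma=\exp\Big(-\sum_k\varphi_k\Big),\qquad\Psi'=1/\sigma .$$
By \eqref{far} and disjointness, $\sum_k|\varphi_k|\le C$ and
\begin{equation}\label{lip}
|\sigma'|\le C/r_k\quad\text{on }B(a,\rho_k/2)\cap\overline\HH,\quad a\in A_k .
\end{equation}
The translates of $\vartheta$ have disjoint supports, so $|\arg\Psi'|\le\theta$. Since also $c\le|\Psi'|\le C$, the map $\Psi$ is a bi-Lipschitz conformal map of $\HH$ onto a domain $\Omega_f$, where $f$ has Lipschitz constant $\Lambda$.

Consider \eqref{HS} with $\sigma$ acting by complex multiplication. Its solutions are time changes, by the clock $\int|\sig\!ma|^2dt$, of reflecting Brownian motion in $\HH$. So (A1) and (A2) hold, and $dL$ does not charge Lebesgue null subsets of $\partial\HH$. By conformal invariance, $X=\Psi(Y)$ is reflecting Brownian motion in $\Omega_f$. It solves \eqref{SK} with the same $W$ and with $dK=|\Psi'(Y)|dL$, as one sees by applying It\^o's formula to $\Psi(Y+i\eta)$ and letting $\eta\to0$. By Lemma \ref{stab}, it remains to disprove pathwise uniqueness for \eqref{HS}.

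\subsection{The local time spent at small separations.}
From now on we consider the kicked pair with $\delta=h_n$, $B=2$ and
$$\tau=\inf\{t\ge0:|D(t)|\ge h_1\}\in(0,\infty].$$

\begin{proposition}\label{P2}
If $M$ is large, there are $C$ and $\varsigma\in(0,1)$, independent of $n\ge4$, such that the total length of the kicks has expectation at most $C\varsigma^n$, and
\begin{equation}\label{occ}
\E\int_0^\tau1_{\{h_{k+1}\le|D|\le h_k\}}1_{\mathcal C}(Y)\,dL\le Ck^{43}\varsigma^k,\qquad3\le k<n .
\end{equation}
\end{proposition}

This implies the theorem. Indeed, suppose that pathwise uniqueness holds. By Lemma \ref{stab}, $\sup_{t\le1}|D|\to0$ in probability as $n\to\infty$. We have $|D|\ge h_n$ on $[0,\tau)$, and the law of $Y$ does not depend on $n$. Summing \eqref{occ} over $l\le k<n$ and letting $n\to\infty$, we get
$$\E\int_0^11_{\mathcal C}(Y)\,dL\le C\sum_{k\ge l}k^{43}\varsigma^k\qquad\text{for every }l\ge3 .$$
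So the left side vanishes. This is impossible, since $\mathcal C$ has positive measure.

\medskip
Two lemmas are needed for the proposition. In them, probabilities and expectations are conditional on the past at the starting time. For $a\in A_k$, we call
$$\mathcal G_a=\{y:\ |y-a|\le2Rr_k,\ y_2\ge r_k/R\}$$
a \emph{gate} of generation $k$. A \emph{$k$-visit} begins when $|Y-a|\le s_k$ for some $a\in A_k$ and no $k$-visit is in progress. It ends when $|Y-a|=2s_k$.

\begin{lemma}\label{gate}
The following holds if $R$, and then $M$, are large enough.

\noindent(i) During a $k$-visit, $Y$ enters a gate of generation $k$ with probability at least $c/\log m_k$.

\noindent(ii) Let $2\le k<n$, and suppose that $|D|=4h_k$ and $|D_1|\ge h_k$ at a stopping time $T_0<\tau$. There is a finite stopping time $T_1$ such that $h_k/2\le|D|\le6h_k$ on $[T_0,T_1]$ and, with probability at least $1/2$, $Y(T_1)$ lies in a gate of generation at most $k$.
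\end{lemma}

\begin{proof}
\emph{Step 1.} Suppose that $|Y-a|\le Rr_j$ for some $a\in A_j$, and run until $Z\ge r_j/R$ or $|Y-a|=2Rr_j$. By It\^o's formula for $Z^2$, the expected duration is at most $Cr_j^2/R^2$. Since $Y_1$ is a martingale, we end in $\mathcal G_a$ with probability at least $1-CR^{-4}$.

Now $\log|Y-a|$ is a local martingale away from $a$. So a $k$-visit reaches $\{|y-a|\le Rr_k\}$ with probability at least $c/\log m_k$. This proves (i).

\emph{Step 2.} For (ii), we stop as soon as $|D_1|\le h_k/2$ or $|D|\ge6h_k$. No kick occurs before that. Subject to this rule, we first wait until the time $T$ at which $Y$ hits
$$E=\{y:\ |y-a|\le Rr_j\text{ for some }j\le k\text{ and }a\in A_j\},$$
and we then perform Step 1. This defines $T_1$, which is finite by recurrence. We claim that
\begin{equation}\label{small}
\E\int_{T_0}^{T_1}|\Sigma|^2dt\le Ch_k^2\big(R^{-2}+m_k^{-2}\log m_k\big).
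\end{equation}
Granting this, apply maximal inequalities to $D_1$ and to $|D|^2$, using \eqref{D}. They show that the stopping rule is used with small probability, and (ii) follows.

By \eqref{lip}, Step 1 contributes at most $Ch_k^2R^{-2}$ to \eqref{small}. For the time before $T$, put
$$U(y)=\sum_{j\le k}\sum_{a\in A_j}\frac{r_j^2}{|y-a|^2},\qquad P(y)=\sum_{j\le k}\sum_{a\in A_j}\frac{r_j^2}{|y-a|^3}.$$
Off $E$ we have $U\le2R^{-2}$ by \eqref{far}, and $P^2\le U\Delta U$ by the Cauchy--Schwarz inequality. The normal derivative of $U$ vanishes on $\partial\HH$. It\^o's formula for $U(Y)$ thus gives
$$\E\int_{T_0}^{T\wedge T_1}P(Y)^2dt\le CR^{-4}.$$

As $h_k\ll r_k$, the generations $j\le k$ contribute at most $Ch_kP(Y)$ to $|\log\sigma(Y)-\log\sigma(\tilde Y)|$. If $\operatorname{dist}(Y,A_k)>s_k$, the same bound holds for the later generations. Indeed, the sum of the $r_j^2$ over all later centres in one cell of generation $k$ is at most $Cs_kr_{k+1}\le Cr_k^2$. If $\operatorname{dist}(Y,A_k)\le s_k$, we use instead
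$$\Big(\sum_{j>k}|\varphi_j(y)|\Big)^2\le Cg(y_2),\qquad g(z):=(1+z/r_{k+1})^{-2},$$
which follows from $|\varphi_j|\le C(1+y_2/r_j)^{-1}$ and $\sum_j|\varphi_j|\le C$. Altogether, before $T\wedge T_1$,
$$|\Sigma|^2\le Ch_k^2P(Y)^2+C1_{\{\operatorname{dist}(Y,A_k)\le s_k\}}\big(g(Z)+g(\tilde Z)\big).$$
By Lemma \ref{KKl}, the last term contributes at most $Cr_{k+1}s_k\le Ch_k^2/m_k^2$ in expectation during each $k$-visit. By Step 1, the expected number of $k$-visits begun before $T$ is at most $C\log m_k$. This proves \eqref{small}.
\end{proof}

We now fix $R$, and let constants depend on it. The process $D_1$ is the sum of a continuous martingale and the kicks. By Tanaka's formula, $|D_1|-\Gamma$ is a martingale, where $\Gamma$ is the local time of $D_1$ at zero plus the total length of the kicks so far.

\begin{lemma}\label{flip}
There is $c_1>0$ such that the following holds for large $M$. Suppose that at a stopping time $T_0<\tau$ we have $Y\in\mathcal G_a$ with $a\in A_j$, and $h:=|D|\le6\min(h_j,h_2)$. Then there is a finite stopping time $T_1$ such that $c_1h\le|D|\le h/c_1$ and $|Y-a|<\rho_j$ on $[T_0,T_1]$, and
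$$\E[\Gamma(T_1)-\Gamma(T_0)]\ge c_1h .$$
\end{lemma}

We call the interval $[T_0,T_1]$ a \emph{trial}.

\begin{proof}
Write $r=r_j$, $b_\pm=\Psi(a\pm r/2)$, $X=\Psi(Y)$ and $\tilde X=\Psi(\tilde Y)$. On $a\pm r[1/4,3/4]$ we have $\arg\Psi'=\pm\theta$. Since $\Psi$ is bi-Lipschitz, there is $l=cr$ such that $\Omega_f\cap B(b_\pm,10l)$ is a half disc. Its flat side $I_\pm$ has direction $e^{\pm i\theta}$, and we denote the inner normal there by $\nn_\pm$. The vector $(X-\tilde X)(T_0)$ has a projection of length at least $ch$ on one of these two directions. Suppose that it is $\alpha e^{i\theta}$, with $\alpha$ real. The other case is symmetric.

Prescribe a path for $W$ which would move $X$ as follows.
\begin{enumerate}
\item Go to $b_++l\nn_+$, staying at distance at least $cr$ from the boundary.
\item Apply the displacement $-2l\nn_+$, and then the displacement $l\nn_+$.
\item Go to $b_-+l\nn_-$, staying at distance at least $cr$ from the boundary.
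\item Apply the displacement $-2l\nn_-$.
\end{enumerate}
In 1 and 3 we can use images of segments under $\Psi$, so the path has length at most $Cr$. We run it at constant speed in time $r^2$. By the Cameron--Martin formula, for each fixed $\eta>0$ the probability that $W$ stays within $\eta r$ of this path is at least $c_\eta>0$. We fix $\eta$ small and take $M$ so large that $h\le\eta r$.

Let $T_1$ be the first time at which $W$ leaves this tube, or a kick occurs, or $X$ and $\tilde X$ are both on $I_-$. Before $T_1$ they touch the boundary only on $I_\pm$, where the reflection is that of a half plane. In stage 2 the tangential component of $X-\tilde X$ is constant, and its normal component decreases to zero. So at some time both points are on $I_+$ and $X-\tilde X=\alpha e^{i\theta}$. Likewise, at some time in stage 4 both are on $I_-$ and
$$X-\tilde X=\alpha\cos(2\theta)\,e^{-i\theta}.$$
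In particular $|X-\tilde X|$ is nonincreasing and at least $|\alpha\cos2\theta|$ before $T_1$. A kick multiplies $|D|$ by a factor between $2$ and $3$. This gives the bounds on $|D|$, and $|Y-a|\le Cr<\rho_j$.

When both points are on the boundary, $D$ is real and has the sign of $\operatorname{Re}(X-\tilde X)$. But $\cos2\theta<0$. Hence, if $W$ stays in the tube, there are two possibilities. Either there is a kick, and $\Gamma$ jumps by $2|D(T_1-)|\ge ch$. Or $D_1$ vanishes before $T_1$, and $|D_1(T_1)|\ge ch$. If $T'$ is the first zero of $D_1$ after $T_0$, optional stopping gives
$$\E[\Gamma(T_1)-\Gamma(T_0)]\ge\E\big[|D_1(T_1)|;\ T'<T_1\big].$$
One of the two possibilities has probability at least $c_\eta/2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Fix $M$ so large that both lemmas hold and $h_{k+1}/h_k<c_1/6$ for all $k$. Put
$$\lambda_k=\E\int_{[0,\tau)}1_{\{|D(t-)|\le h_k\}}\,d\Gamma(t)\le h_1 .$$

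\emph{Step 1: $\lambda_k$ decays geometrically.} Let $2\le k<n$. A \emph{$k$-cycle} begins, before $\tau$, whenever $|D|\le h_k$ and no $k$-cycle is in progress. Its first phase lasts until $|D|=4h_k$. If $|D_1|<h_k$ at that time, the cycle ends. Otherwise we call it \emph{good}, and we continue up to the time $T_1$ of Lemma \ref{gate}(ii). If $Y$ is then in a gate of generation at most $k$, we add a trial. Let $N_k$ be the number of $k$-cycles.

Throughout a cycle, $|D|\le6h_k/c_1<h_{k-1}$. So the expected increase of $\Gamma$ in a cycle is at most $Ch_k$, and
\begin{equation}\label{up}
\lambda_k\le Ch_k\,\E N_k .
\end{equation}

The martingale parts of $D_1$ and $D_2$ have the same quadratic variation. Reflection decreases $|D_2|$, and kicks increase $|D_1|$. Hence $D_1^2-D_2^2$ is a submartingale. In the first phase it starts at or above $-h_k^2$ and never exceeds $16h_k^2$. It is at most $-14h_k^2$ at the end of that phase if the cycle is not good. So, with probability at least $13/30$, either the cycle is good or its first phase never ends. The latter can happen only once.

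After the first phase of a good cycle we have $h_{k+1}<|D|<h_{k-1}$. By Lemmas \ref{gate} and \ref{flip}, $\Gamma$ then increases by at least $ch_k$ in expectation. Therefore
\begin{equation}\label{low}
h_k\,\E N_k\le C(h_k+\lambda_{k-1}-\lambda_{k+1}).
\end{equation}
Since $\lambda_{k+1}\le\lambda_k$, the inequalities \eqref{up} and \eqref{low} give
$$\lambda_{k+1}\le\frac C{C+1}\,(\lambda_{k-1}+h_k).$$
Let $N_n$ be the number of kicks, so that $2h_n\E N_n\le\lambda_n$. We conclude that, for some $\varsigma<1$,
\begin{equation}\label{geo}
\lambda_k+h_k\,\E N_k\le C\varsigma^k,\qquad2\le k\le n .
\end{equation}
The case $k=n$ is the assertion about the kicks.

\emph{Step 2: proof of \eqref{occ}.} Let $3\le k<n$. A \emph{period} begins, before $\tau$, whenever $Y\in\mathcal C$, $h_{k+1}\le|D|\le h_k$, and no period is in progress. We wait for the first of the following events:

(a) $|D(t-)|\le h_{k+2}$;

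(b) $|D(t)|\ge h_{k-1}$;

(c) $Y$ enters a gate of generation $k-1$.

\noindent In cases (a) and (b) the period ends at once. In case (c) it ends after a trial.

The process $\int1_{\mathcal C}(Y)dL$ is constant during a trial, and it increases only during $(k-1)$-visits. In each visit its expected increase is at most $2s_{k-1}$, since $Z-L$ is a martingale. By Lemma \ref{gate}(i), its expected increase in one period is at most $Cs_{k-1}\log m_{k-1}$.

It remains to count the periods. A period of type (a) ends at the beginning of a new $(k+2)$-cycle if $k+2<n$, ends with a kick if $k+2=n$, and cannot occur if $k+2>n$. Periods of type (b) begin in distinct $k$-cycles. The trial in a period of type (c) increases $\Gamma$ by at least $c_1h_{k+2}$ in expectation, while $|D|<h_{k-2}$. So the expected number of these periods is at most $C\lambda_{k-2}/h_{k+2}$. At most one period is infinite. By \eqref{geo}, the expected total number of periods is at most $C\varsigma^k/h_{k+2}$. Finally,
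$$\frac{s_{k-1}\log m_{k-1}}{h_{k+2}}=(m_{k-1}m_km_{k+1})^6\,m_{k+2}^3\log m_{k-1}\le Ck^{43}.$$
This gives \eqref{occ} and ends the proof of Theorem \ref{th2}.
\end{proof}

\appendix
\section{Appendix: reflected equations in the half space}

The first lemma is the simplest use of \eqref{KK}. It is a reflected version of the occupation estimate in \cite{BEP}.

\begin{lemma}\label{KKl}
Assume (A1), and let $Y$ solve \eqref{HS}, possibly with kicks. For continuous $g\ge0$ and stopping times $T_0\le T_1$,
$$\E\Big[\int_{T_0}^{T_1}g(Z)\,dt\,\Big|\,\mathcal F_{T_0}\Big]\le C\|g\|_{L^1(0,\infty)}\,\E\Big[\sup_{[T_0,T_1]}Z\,\Big|\,\mathcal F_{T_0}\Big].$$
\end{lemma}

\begin{proof}
Let $V''=g$ and $V(0)=V'(0)=0$, so that $0\le V(z)\le z\|g\|_{L^1}$. It\^o's formula for $V(Z)$ has no $dL$ term, and $d\langle Z\rangle\ge c\,dt$.
\end{proof}

For the second lemma, let $0<\gamma<1$ and let $f\in C^{1,\gamma}(\R^{d-1})$ be $2\pi$-periodic in each variable. Let $\phi:\overline\HH\to\R^d$ be bounded, periodic in $y'$ and harmonic, with
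$$\partial_d\phi_i=\partial_if\quad(i<d),\qquad\phi_d=-f\qquad\text{on }\partial\HH .$$
By Schauder theory, $\nabla\phi\in C^\gamma(\overline\HH)$. Put $\Theta(y)=y+\eps f(y')\chi(y_d)e_d$.

\begin{lemma}\label{coord}
There are $\eps_0$ and $C$, depending only on $d$, $\gamma$ and a bound for $\|f\|_{C^{1,\gamma}}$, with the following property. For $\eps\le\eps_0$ there is a $C^{1,\gamma}$ diffeomorphism $\Phi:\overline{\Omega_{\eps f}}\to\overline\HH$ such that
\begin{equation}\label{exp}
\|(\nabla\Phi)\circ\Theta-I-\eps\nabla\phi\|_{C^\gamma(\overline\HH)}\le C\eps^2 .
\end{equation}
A process $X$ solves \eqref{SK} if and only if $Y=\Phi(X)$ solves \eqref{HS} with $\sigma=(\nabla\Phi)\circ\Phi^{-1}$, and then $dL=\partial_{\nn}\Phi_d\,dK$. This $\sigma$ satisfies (A1) and (A2), and
\begin{equation}\label{Sig}
|\sigma(y)-\sigma(\tilde y)|\le C\eps\,|y-\tilde y|\,(y_d+|y-\tilde y|)^{\gamma-1}.
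\end{equation}
\end{lemma}

\begin{proof}
We look for a harmonic $\Phi$ with $\partial_{\nn}\Phi_i=0$ for $i<d$ and $\Phi_d=0$ on the boundary. The map $\Theta$ turns Laplace's equation into $\operatorname{div}(A\nabla u)=0$, where $\|A-I\|_{C^\gamma}\le C\eps$, $A=I$ for $y_d\ge2$, and $A_{di}=-\eps\partial_if$ on $\partial\HH$ for $i<d$. The components of $\Theta$ solve this equation. Writing $\Phi\circ\Theta=\Theta+\eps\phi+v$, we therefore need
$$\operatorname{div}(\nabla v_i+H_i)=0,\qquad H_i=(A-I)\nabla(\eps\phi_i+v_i),$$
with $e_d\cdot(\nabla v_i+H_i)=0$ for $i<d$ and $v_d=0$ on $\partial\HH$.

For given periodic $H_i\in C^\gamma$ supported in $\{y_d\le2\}$, these are Neumann and Dirichlet problems for the Laplacian. By the energy and Schauder estimates, their periodic solutions of finite energy satisfy $\|\nabla v_i\|_{C^\gamma}\le C\|H_i\|_{C^\gamma}$. The contraction principle gives $v$ with $\|\nabla v\|_{C^\gamma}\le C\eps^2$, and \eqref{exp} follows. The map $\Phi\circ\Theta$ has gradient $I+O(\eps)$ and preserves $\partial\HH$, so it is a diffeomorphism of $\overline\HH$.

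We have $[\nabla\Phi]_{C^\gamma}\le C\eps$. By harmonicity, $|\nabla^2\Phi|\le C\eps\operatorname{dist}(\cdot,\partial\Omega_{\eps f})^{\gamma-1}$. These two bounds give \eqref{Sig}. Property (A1) is clear. Property (A2) is the theorem of Stroock and Varadhan \cite{SV} that the submartingale problem in a half space is well posed when the diffusion matrix is bounded, continuous and uniformly elliptic and the reflection is along $e_d$.

If $X$ solves \eqref{SK}, apply It\^o's formula to the smooth harmonic map $\Phi(\cdot+\eta e_d)$ and let $\eta\to0$. This gives \eqref{HS}. Conversely, let $Y$ solve \eqref{HS}. The map $\Psi=\Phi^{-1}$ satisfies $\sigma\sigma^*:\nabla^2\Psi=0$ and $|\nabla^2\Psi|\le Cy_d^{\gamma-1}$ in $\HH$. So the $dt$ term in It\^o's formula for $\Psi(Y+\eta e_d)$ is bounded by $C\eta^\gamma(Z+\eta)^{\gamma-1}$. Its integral tends to zero by Lemma \ref{KKl}, after localization. The other terms converge to those of \eqref{SK}, because $\partial_d\Psi=\nn/\partial_{\nn}\Phi_d$ on the boundary.
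\end{proof}

\begin{lemma}\label{stab}
Assume (A1) and (A2), and fix the starting point. Consider kicked pairs with $\delta\to0$ for which the total length of the kicks tends to zero in probability. If pathwise uniqueness holds for \eqref{HS} from that point, then $\sup_{0\le t\le1}|D(t)|\to0$ in probability. If it fails, then no solution from that point is strong.
\end{lemma}

\begin{proof}
We work in the original time. The martingale parts of $Y$ and $\tilde Y$ are tight, and reflection in $\HH$ is a continuous map on paths. So the triples $(Y,\tilde Y,W)$ are tight, with continuous limits. By Lemma \ref{KKl}, the expected time spent in $\{y_d\le2\eta\}$ before time $T$ is at most $C_T\eta$. Up to an error which is uniformly small in $L^2$, we may thus replace $\sigma$ in the stochastic integrals by the continuous function $\sigma\,(1-\chi(y_d/\eta))$. Hence every limit point is a pair of solutions of \eqref{HS} with a common Brownian motion. Under pathwise uniqueness they coincide, and $D\to0$ locally uniformly in probability. The hitting time of $\partial\HH$ is finite and has a fixed law, so the first assertion follows.

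Finally, $W=\int\sigma^{-1}(Y)\,d(Y-e_dL)$ is a functional of $Y$. By (A2), all solutions therefore have the same joint law with $W$. If one of them were a function of $W$, all of them would be that same function, and pathwise uniqueness would hold.
\end{proof}

\end{document}
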